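\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\tr}{tr}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathfrak{O}}
\newcommand{\G}{\mathcal{G}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title{Quaternionic hyperbolic reflection groups in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that quaternionic hyperbolic space of every dimension $n\ge 2$ admits a discrete reflection group of finite covolume. Thus the dimension bound for real hyperbolic reflection groups has no quaternionic analogue. The groups are the isometry groups of the self-dual lattices of signature $(n,1)$ over the maximal quaternion order of discriminant 3. Each is generated by $n+4$ reflections, and also by seven elements.
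\end{abstract}

\maketitle

\section{Introduction}
The finite groups generated by quaternionic reflections were determined by Cohen \cite{cohen}, and his tables in rank two have been revised by Taylor \cite{taylor} and Waldron \cite{waldron}. These groups preserve a positive definite hermitian form. If the form has signature $(n,1)$, its isometries act on quaternionic hyperbolic $n$-space, and the place of the finite groups is taken by the discrete reflection groups of finite covolume. The first question about their classification is whether $n$ is bounded.

Over the real numbers it is. Vinberg \cite{vinberg} proved that there is no cocompact hyperbolic reflection group in dimension 30 or more, and Prokhorov \cite{prokhorov} and Khovanskii \cite{khovanskii} proved that there is none of finite covolume in dimension 996 or more. Over the quaternions, Allcock \cite{allcock-new,allcock-leech} used lattices over the Hurwitz integers to construct examples for $n=1,2,3,5$ and $7$. As far as we know, no larger dimension occurs in the literature. The corresponding existence question for complex reflections is discussed in \cite{mpp}, which also treats the Hurwitz group with $n=2$. For real hyperbolic lattices generated by elements of finite order, see \cite[Problem 10.1]{belolipetsky}.

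Our main result is Theorem \ref{thm:main}: \emph{for every $n\ge 2$, the group of matrices over $\Z[\omega,j]$ that preserve the standard hermitian form of signature $(n,1)$ is generated by reflections}. Here $\omega$ is a complex cube root of unity. Consequently there are quaternionic hyperbolic reflection groups of finite covolume in all dimensions.

Allcock's method is a Euclidean algorithm. It depends on estimates for covering radii, which fail as the dimension grows, and we use it only for $n=2$. For larger $n$ we prove that the orthogonality graph on the vectors of norm 1 is connected (Theorem \ref{thm:connected}). Graphs of this kind are familiar from homological stability; see \cite{vogtmann}. Once 2 is inverted, it is easy to join two vertices. To remove the denominators we show that the set of components does not change when a lattice is replaced by a neighbour in the sense of Kneser \cite{kneser}. This invariance in dimension $n$ follows from connectedness in dimension $n-1$, and the induction begins with a direct calculation for $n=3$.

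\section{Notation}
The norm and trace of $q\in\HH$ are $\Norm(q)=q\bar q$ and $\tr(q)=q+\bar q$. Put
\[
 \omega=\tfrac12(-1+\sqrt3\,i),\qquad \theta=\omega-\bar\omega=\sqrt3\,i,\qquad
 \OO=\Z[\omega]\oplus\Z[\omega]j.
\]
Then $\OO$ is a maximal order in the rational quaternion algebra $\Q\OO$ of discriminant 3. Its group of units is the binary dihedral group $\mathcal D_3=\langle-\omega,j\rangle$ of order 12. We shall use the following elementary facts.

\begin{enumerate}[\enspace(a)]
\item Every complex number is within squared distance $\frac13$ of $\Z[\omega]$. Hence $\OO$ is Euclidean, and finitely generated torsion-free $\OO$-modules are free.
\item We have $\tr(\omega)=-1$. The elements of trace 0 form the group $\Z\theta\oplus\Z[\omega]j$.
\item The additive group of $\OO$ is generated by the units. It is also generated by the elements of norm 2, because $(1+j)+(\omega-j)$ is a unit.
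\item We have $\OO/2\OO\simeq M_2(\F_2)$. Its simple module is $S=\Z[\omega]/2\Z[\omega]$, with $j$ acting as complex conjugation. If $0\ne s\in S$, then $S=\{0,s,\omega s,\bar\omega s\}$. The annihilator of $1\in S$ is $\OO(1+j)$.
\item If $s,s'\in S$, $s\ne0$ and $t\in\Z$, there exists $\mu\in\OO$ with $\tr(\mu)=t$ and $\mu s=s'$. Indeed we may take $\mu=-t\omega+\xi j$ for a suitable $\xi\in\Z[\omega]$.
\end{enumerate}

As in \cite{taylor}, scalars act on the left, linear maps act on the right, and a hermitian form satisfies $(\lambda u\mid\mu v)=\lambda(u\mid v)\bar\mu$. The \emph{norm} of a vector $v$ is $(v\mid v)$. A \emph{unit vector} has norm 1 and a \emph{null vector} is a non-zero vector of norm 0. If $(a\mid a)>0$ and $\xi\ne1$ is a quaternion of finite order, the isometry
\[
 s_{a,\xi}: v\mapsto v-\frac{(v\mid a)}{(a\mid a)}(1-\xi)a
\]
is a \emph{reflection}.

A \emph{lattice} is the $\OO$-span of a basis of a non-degenerate hermitian space $V$ over $\Q\OO$. For a submodule $A$ of $V$ put $A^*=\{\,v\in V : (v\mid A)\subseteq\OO\,\}$. Then $A$ is \emph{integral} if $A\subseteq A^*$ and \emph{self-dual} if $A=A^*$. An integral lattice containing $a$ is preserved by $s_{a,\xi}$ if $a$ has norm 1 and $\xi\in\mathcal D_3$, or if $a$ has norm 2 and $\xi=-1$. A self-dual lattice of smaller rank inside a self-dual lattice is an orthogonal summand, and its complement is self-dual.

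Let $I_{n,1}$ be the lattice with orthogonal basis $e_0,e_1,\dots,e_n$, where $e_0$ has norm $-1$ and the others have norm 1. Let $\Gamma_n$ be its isometry group. By the theorem of Borel and Harish-Chandra \cite{bhc}, $\Gamma_n$ is a discrete subgroup of finite covolume in $\U_{n,1}(\HH)=\mathrm{Sp}(n,1)$. It acts on quaternionic hyperbolic space $X_n$, the set of lines of negative norm in $\HH^{n+1}$.

\begin{defn}
The vertices of the graph $\G(M)$ are the unit vectors of the lattice $M$, taken up to multiplication by units. Two vertices are adjacent if they are orthogonal. The set of connected components of $\G(M)$ is denoted by $\pi_0(M)$.
\end{defn}

\section{Self-dual lattices and the group $\Gamma_2$}
A \emph{hyperbolic pair} is a pair of null vectors $\rho,\rho'$ such that $(\rho'\mid\rho)=1$. It spans a self-dual lattice, in which $\rho'+\mu\rho$ has norm $\tr(\mu)$. A vector of a lattice is \emph{primitive} if it spans a direct summand.

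\begin{lemma}\label{lemma:unique}
Let $L$ be self-dual of signature $(n,1)$. Then $L\simeq I_{n,1}$. If $n\ge1$, then $L$ contains null vectors, and every primitive null vector belongs to a hyperbolic pair in $L$.
\end{lemma}

\begin{proof}
The case $n=0$ is clear. If $n\ge1$, the norm is an indefinite rational quadratic form in at least eight variables, so by Meyer's theorem there is a null vector. If $\rho$ is a primitive null vector, choose $v\in L$ with $(v\mid\rho)=1$ and put $\rho'=v+(v\mid v)\omega\rho$. Then $\rho,\rho'$ is a hyperbolic pair. Finally, split off the unit vector $\rho'-\omega\rho$ and use induction on $n$.
\end{proof}

In the rest of this section $L$ is self-dual of signature $(2,1)$. Every primitive null vector $\rho$ belongs to a \emph{frame}, that is, a basis $c,\rho',\rho$ consisting of a hyperbolic pair and a unit vector $c$ orthogonal to it. Write $(x;m,\mu)$ for $xc+m\rho'+\mu\rho$, so that
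\[
 \bigl((x;m,\mu)\mid(x';m',\mu')\bigr)=x\bar x'+m\bar\mu'+\mu\bar m'.
\]
For $y,\nu\in\OO$ with $\tr(\nu)=-\Norm(y)$, the \emph{translation} $T_{y,\nu}$ is the isometry
\[
 \rho\mapsto\rho,\qquad c\mapsto c-\bar y\rho,\qquad \rho'\mapsto(y;1,\nu).
\]
We have
\begin{equation}\label{eq:T}
 (x;1,\mu)T_{y,\nu}=(x+y;1,\mu+\nu-x\bar y),\qquad
 T_{x,\mu}T_{y,\nu}=T_{x+y,\,\mu+\nu-x\bar y}.
\end{equation}
The translations act simply transitively on the null vectors $v\in L$ with $(v\mid\rho)=1$. The next two proofs follow the method of \cite{allcock-new}.

\begin{lemma}\label{lemma:euclid}
Up to unit multiples, any two primitive null vectors of $L$ are joined by a sequence of primitive null vectors in which consecutive terms form hyperbolic pairs.
\end{lemma}

\begin{proof}
Let $v$ and $\rho$ be the two vectors. If they are orthogonal, each is a unit multiple of the other. Otherwise, by induction on $\Norm((v\mid\rho))$, it is enough to find a null vector $w=(y;1,\nu)\in L$ such that $\Norm((v\mid w))<\Norm((v\mid\rho))$.

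Rescale $v$ so that $v=(x;1,\mu)$ with $x,\mu\in\Q\OO$. After a translation we may suppose that $x=x_1+x_2j$, where $x_1,x_2$ are complex and $|x_1|^2,|x_2|^2\le\frac13$. The real part of
\[
 (v\mid w)=x\bar y+\bar\nu+\mu
\]
is $-\frac12\Norm(x-y)$. Given $y$, we may change $\nu$ by any element of $\Z\theta\oplus\Z[\omega]j$. Choose it so that the component of $(v\mid w)$ in $\mathbb Cj$ has norm at most $\frac13$ and the coefficient $t_y$ of $i$ has least absolute value. It suffices to find $y$ such that
\begin{equation}\label{eq:bound}
 \tfrac14\Norm(x-y)^2+t_y^2<\tfrac23.
\end{equation}

If $t_0^2<\frac59$, then $y=0$ will do. Otherwise $\frac{\sqrt5}3\le|t_0|\le\frac{\sqrt3}2$, and we take $y$ to be a unit of $\Z[\omega]$ making an angle of at most $\pi/6$ with $x_1$. Then
\[
 \Norm(x-y)\le1+|x_1|^2-\sqrt3\,|x_1|+|x_2|^2\le\tfrac43.
\]
Since $\tr(\nu)=-1$, we have $t_y\equiv t_0+\frac{\sqrt3}2+\operatorname{Im}(x_1\bar y)\pmod{\sqrt3}$. Therefore
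\[
 |t_y|\le\tfrac{\sqrt3}2-\tfrac{\sqrt5}3+\tfrac1{2\sqrt3}<0.41.
\]
Thus $t_y^2<\frac29$ and \eqref{eq:bound} holds.
\end{proof}

\begin{thm}\label{thm:two}
The group $\Gamma_2$ is generated by the six reflections
\[
 s_{c,-\omega},\quad s_{c,j},\quad s_{c+\rho,-\omega},\quad
 s_{(1+j)c+\rho,-1},\quad s_{\rho'-\omega\rho,-\omega},\quad s_{\rho+\rho',-1}.
\]
\end{thm}

\begin{proof}
Let $R$ be the group they generate. It contains $s_{c,\xi}$ for all $1\ne\xi\in\mathcal D_3$. Direct calculation gives
\[
 s_{c,-\omega}^{-1}\,s_{c+\rho,-\omega}=T_{\bar\omega,\bar\omega},\qquad
 s_{(1+j)c+\rho,-1}\,s_{c,-1}=T_{1+j,-1}
\]
and $s_{c,\xi}^{-1}T_{y,\nu}s_{c,\xi}=T_{y\xi,\nu}$. Hence $T_{y,\bar\omega}\in R$ for every unit $y$. By \eqref{eq:T}, the commutator of $T_{1,\bar\omega}$ and $T_{\omega,\bar\omega}$ is $T_{0,\pm\theta}$, and
\[
 T_{1,\bar\omega}T_{j,\bar\omega}=T_{1+j,-1}T_{0,j-\theta}.
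\]
So $R$ contains $T_{0,\theta}$ and $T_{0,j}$.

The reflection $s=s_{\rho+\rho',-1}$ interchanges $\rho$ and $-\rho'$. The element $g=s_{\rho'-\omega\rho,-\omega}\,s$ sends $\rho$ to $-\bar\omega\rho$, and therefore $g^{-1}T_{0,j}g=T_{0,\bar\omega j}$. It follows from (b) and (c) that $R$ contains all translations. An isometry fixing $\rho$ and $\rho'$ is the identity or some $s_{c,\xi}$, so $R$ contains the stabiliser of $\rho$.

The product $sT_{0,j}sT_{0,j}s$ sends $\rho$ to $-j\rho$. Since $-\bar\omega$ and $-j$ generate $\mathcal D_3$, the orbit $\rho R$ is closed under multiplication by units. It contains $\rho'$, and hence every null vector forming a hyperbolic pair with $\rho$. By Lemma \ref{lemma:euclid} it contains all primitive null vectors. Thus $R=\Gamma_2$.
\end{proof}

\begin{lemma}\label{lemma:parallel}
The unit vectors $c+\nu\rho$, for $\nu\in\OO$, lie in one component of $\G(L)$.
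\end{lemma}

\begin{proof}
The action of the translations shows that the elements $\nu$ for which $c+\nu\rho$ is in the component of $c$ form an additive group. If $\Norm(\nu)=2$, then
\[
 (1;0,0),\quad(0;1,-\omega),\quad(-\bar\nu;1,\bar\omega),\quad(1;0,\nu)
\]
is a path in $\G(L)$. Now apply (c).
\end{proof}

\section{Sublattices of index four}
\begin{defn}
A \emph{kernel} in a lattice $L$ is the kernel of an $\OO$-linear map $\varphi:L\to S$. Thus it is either $L$ or a sublattice of index 4.
\end{defn}

\begin{lemma}\label{lemma:exists}
Let $L$ be self-dual of signature $(m,1)$.
\begin{enumerate}[\enspace(i)]
\item If $m\ge1$, every kernel in $L$ contains a unit vector.
\item If $m\ge2$, the intersection of any two kernels in $L$ contains a unit vector.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $L=I_{m,1}$. Let $M=\ker\varphi$ and let $\rho,\rho'$ be a hyperbolic pair spanning $I_{1,1}$. Interchanging them if necessary, we may suppose that either $\varphi(\rho)\ne0$ or $\varphi(\rho)=\varphi(\rho')=0$. By (e), for every $t\in\Z$ there is a vector $\rho'+\mu\rho\in M$ of norm $t$. Taking $t=1$ proves (i).

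For (ii) it suffices, by (i), to find a hyperbolic pair in $M$. Taking $t=0$ and changing notation, we obtain a frame $c,\rho',\rho$ of $I_{2,1}$ with $\varphi(\rho)=0$. If $\varphi(\rho')=0$, we are done. If $\varphi(c)\ne0$, then $M$ contains a null vector $(x;1,\mu)$, and again we are done. In the remaining case choose $\mu$ with $\tr(\mu)=-1$ and $\mu\varphi(\rho')=0$. Then the preceding case applies to the frame
\[
 c-\rho',\quad \rho',\quad c+\rho+\mu\rho'.\qedhere
\]
\end{proof}

\subsection{Signature $(3,1)$.}
In this subsection $L$ is self-dual of signature $(3,1)$ and $M=\ker\varphi$ is a kernel in $L$. For unit vectors $a,b\in M$ we write $a\sim b$ if they lie in the same component of $\G(M)$.

\begin{lemma}\label{lemma:tangent}
If $b,b'\in M$ are unit vectors and $\Norm((b'\mid b))\le1$, then $b\sim b'$.
\end{lemma}

\begin{proof}
We may suppose that $(b'\mid b)=1$ and $b'\ne b$. Then $b'=b+\nu\rho$, where $\rho$ is a primitive null vector of $L\cap b^\perp$. Extend it to a frame $c,\rho',\rho$ of that lattice.

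If $\varphi(\rho)\ne0$ or $\varphi(c)=0$, then $M$ contains a vector $c+\lambda\rho$, and this is adjacent to both $b$ and $b'$. Otherwise $M$ contains $\rho$ and a null vector $\rho''=xc+\rho'+\mu\rho$. In this case apply Lemma \ref{lemma:parallel} to the self-dual sublattice of $M$ with frame $b,\rho'',\rho$.
\end{proof}

Fix a unit vector $e\in L$. For a primitive null vector $\rho\in L\cap e^\perp$, let $\Sigma(\rho)$ be the set of unit vectors $a\in M$ such that $\Norm((a\mid\rho))\le1$.

\begin{lemma}\label{lemma:star}
The set $\Sigma(\rho)$ is contained in one component of $\G(M)$.
\end{lemma}

\begin{proof}
Extend $\rho$ to a frame $c,\rho',\rho$ of $L\cap e^\perp$. Then $L\cap\rho^\perp$ has basis $e,c,\rho$. Call $(a\mid\rho)$ the \emph{height} of $a$. We need only consider heights 0 and 1. A unit vector of height 0 is congruent modulo $\OO\rho$ to a unit multiple of $e$ or $c$. By Lemma \ref{lemma:tangent}, those which belong to $M$ lie in one component.

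\smallskip\noindent\emph{Case 1: $M$ contains a unit vector $b$ of height $0$.}
Let $a\in\Sigma(\rho)$ have height 1. Then $b_0=b-(b\mid a)\rho$ is orthogonal to $a$. If $\varphi(\rho)=0$, then $b_0\in M$. If not, then by (d) we have $b_0+\lambda\rho\in M$ for some $\lambda\in\{0,1,\omega,\bar\omega\}$, and $(b_0+\lambda\rho\mid a)=\lambda$. In either event Lemma \ref{lemma:tangent} gives $a\sim b$.

\smallskip\noindent\emph{Case 2: $M$ contains no unit vector of height $0$.}
Then $\varphi(\rho)=0$, and after multiplying $e$ and $c$ by units we have $\varphi(e)=\varphi(c)=1$. Thus
\[
 M\cap\rho^\perp=\OO(e-c)+\OO(1+j)e+\OO\rho.
\]
Modulo $\OO\rho$, this group is generated by vectors $r$ of norm 2.

Let $a,a'\in\Sigma(\rho)$ have height 1. Given $r\in M\cap\rho^\perp$ of norm 2, add a multiple of $\rho$ so that $(r\mid a)=0$. Then $a_r=a+r-\rho$ is a unit vector of $M$ which has height 1 and is orthogonal to $a$. Since $a'-a\in M\cap\rho^\perp$, a sequence of such steps reduces us to the case $a'=a+z\rho$. Comparing norms, we have $\tr(z)=0$.

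By (b) it remains to prove $a\sim a+z\rho$, for all $a$, when $z$ is a unit in $\Z[\omega]j$ and when $z=\theta$. In the first case this follows from Lemma \ref{lemma:tangent}, because $(a+z\rho\mid a_r)=z$. In the second case, since $\theta=1+2\omega$,
\[
 a,\quad a+r-\rho,\quad a-\omega r+2\omega\rho,\quad a+\theta\rho
\]
is a path in $\G(M)$.
\end{proof}

\begin{thm}\label{thm:base}
For every unit vector $e\in L$, the unit vectors of $M\cap e^\perp$ lie in one component of $\G(M)$.
\end{thm}

\begin{proof}
By Lemma \ref{lemma:unique}, each of them is orthogonal to a primitive null vector $\rho$ of $L\cap e^\perp$, and so belongs to $\Sigma(\rho)$. In view of Lemmas \ref{lemma:euclid} and \ref{lemma:star}, it suffices to show that $\Sigma(\rho)$ meets $\Sigma(\rho')$ whenever $c,\rho',\rho$ is a frame of $L\cap e^\perp$.

If $\varphi(\rho)\ne0$, both sets contain $c+\lambda\rho$ for some $\lambda\in\{0,1,\omega,\bar\omega\}$. The case $\varphi(\rho')\ne0$ is symmetric. If $\varphi(\rho)=\varphi(\rho')=0$, both contain $\rho'-\omega\rho$.
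\end{proof}

\subsection{Comparison of components.}
\begin{lemma}\label{lemma:compare}
Let $M$ be a kernel in a self-dual lattice $L$ of signature $(n,1)$, where $n\ge3$. Suppose that for every unit vector $e\in L$, the unit vectors of $M\cap e^\perp$ lie in one component of $\G(M)$. Then the natural map $\pi_0(M)\to\pi_0(L)$ is a bijection.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:exists}\,(i), applied to $L\cap e^\perp$, every vertex $e$ of $\G(L)$ is adjacent to a vertex of $\G(M)$. So the map is surjective.

Let $a_0,a_1,\dots,a_k$ be a path in $\G(L)$ with $a_0,a_k\in M$ and $k\ge1$. The orthogonal complement of $a_{h-1}$ and $a_h$ in $L$ is self-dual of signature $(n-2,1)$, and so it contains a unit vector $b_h\in M$. Both $b_h$ and $b_{h+1}$ are orthogonal to $a_h$, hence they lie in the same component of $\G(M)$. Since $a_0$ is adjacent to $b_1$ and $a_k$ is adjacent to $b_k$, the map is injective.
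\end{proof}

\section{Neighbours}
Fix a self-dual lattice $L_0$ of signature $(n,1)$, where $n\ge3$, and put $\Lambda=L_0[\frac12]$. Let $\mathcal L$ be the set of self-dual lattices $L$ such that $L[\frac12]=\Lambda$.

\subsection{Unit vectors with denominators.}
We use the theorem of Tartakowsky: \emph{a positive definite integral quadratic form in at least five variables represents every sufficiently large integer which it represents over $\Z_p$ for all primes $p$}. See \cite[Ch.~11]{cassels} or \cite{hkk}.

\begin{lemma}\label{lemma:denominators}
If $e,e'\in L_0$ are unit vectors and $\Norm((e'\mid e))>1$, there is a unit vector of $\Lambda$ orthogonal to both.
\end{lemma}

\begin{proof}
The span of $e$ and $e'$ has signature $(1,1)$. Its orthogonal complement $K$ in $L_0$ is therefore positive definite of rank $n-1$, and $q(x)=(x\mid x)$ is a positive definite integral quadratic form on $K$ in $4(n-1)\ge8$ variables.

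Let $J$ be the additive group generated by the inner products of vectors of $K$. It is a two-sided ideal of $\OO$. Extend a basis of $K$ to a basis of the self-dual lattice $L_0\cap e^\perp$, which has rank $n$. The Gram matrix is invertible over the finite ring $\OO/J$, but its first $n-1$ rows vanish modulo $J$ outside the last column. As $n-1\ge2$, this forces $J=\OO$.

Now $\tr((x\mid y))=q(x+y)-q(x)-q(y)$ and $\tr(\OO)=\Z$. So for each prime $p$ there exists $x\in K$ such that $p\nmid q(x)$. The norm maps the maximal order $\OO\otimes\Z_p$ onto $\Z_p$, and $q(\lambda x)=\Norm(\lambda)q(x)$. Thus $q$ represents every element of $\Z_p$. By Tartakowsky's theorem there exists $v\in K$ with $q(v)=4^m$ for some $m$, and $2^{-m}v$ is the required vector.
\end{proof}

\subsection{Chains of lattices.}
For $L,L'\in\mathcal L$ all composition factors of $L/(L\cap L')$ are isomorphic to $S$. Let $d(L,L')$ be their number. Duality preserves indices and $(L+L')^*=L\cap L'$, so $d(L,L')=d(L',L)$. The inequality
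\[
 |L'':L\cap L'\cap L''|\le|L'':L'\cap L''|\;|L':L\cap L'|
\]
shows that $d$ is a metric and that
\begin{equation}\label{eq:between}
 d(L,L'')=d(L,L')+d(L',L'')\quad\text{implies}\quad L\cap L''\subseteq L'.
\end{equation}
Call $L$ and $L'$ \emph{neighbours} if $d(L,L')=1$. In this case $L\cap L'$ is a kernel in both. A \emph{geodesic} from $L$ to $L'$ is a chain of successive neighbours with $d(L,L')$ steps.

For $L\in\mathcal L$ and a finitely generated integral submodule $A$ of $\Lambda$, put
\[
 L[A]=(L\cap A^*)+A.
\]

\begin{lemma}\label{lemma:gate}
We have $L[A]\in\mathcal L$, and $d(L,L[A])$ is the length of $A/(A\cap L)$. If $A\subseteq L'\in\mathcal L$, then
\begin{equation}\label{eq:gate}
 d(L,L')=d(L,L[A])+d(L[A],L').
\end{equation}
\end{lemma}

\begin{proof}
The dual of $L\cap A^*$ is $L+A$. So the dual of $L[A]$ is $(L+A)\cap A^*$, which equals $L[A]$ because $A\subseteq A^*$. The second assertion follows from $L+L[A]=L+A$. If $A\subseteq L'$, then $L'\subseteq A^*$ and hence $L'\cap L[A]=(L'\cap L)+A$. The quotient of this module by $L'\cap L$ is isomorphic to $A/(A\cap L)$, which proves \eqref{eq:gate}.
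\end{proof}

If $L\ne L'$, choose $A$ such that $L\cap L'\subset A\subseteq L'$ and $A/(L\cap L')$ is simple. Then $L[A]$ is a neighbour of $L$ which is closer to $L'$. Thus any two members of $\mathcal L$ are joined by a geodesic.

\begin{lemma}\label{lemma:square}
Suppose that $d(L,L_0)=k$ and that $L_1,L_2$ are distinct neighbours of $L$ at distance $k-1$ from $L_0$. Then $L_1$ and $L_2$ have a common neighbour $L_3$ at distance $k-2$ from $L_0$, and every component of $\G(L)$ contains a unit vector of $L\cap L_1\cap L_2\cap L_3$.
\end{lemma}

\begin{proof}
For $h=1,2$ put $A_h=L_h\cap L_0$. By \eqref{eq:between}, $A_h$ contains $L\cap L_0$, and the quotient is simple. By \eqref{eq:gate}, with $L'=L_h$, we have $L_h=L[A_h]$. In particular $A_1\ne A_2$.

Put $L_3=L[A_1+A_2]$. By Lemma \ref{lemma:gate}, $d(L,L_3)=2$ and $d(L_3,L_0)=k-2$. Applying \eqref{eq:gate} to $A_h\subseteq L_3$ gives $d(L_h,L_3)=1$.

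All four lattices contain $L\cap A_1^*\cap A_2^*$. Each $L\cap A_h^*$ is dual to $L+A_h$, so it has index 4 in $L$ and is a kernel. Given a unit vector $e\in L$, Lemma \ref{lemma:exists}\,(ii), applied to $L\cap e^\perp$, provides a unit vector of $L\cap A_1^*\cap A_2^*$ adjacent to $e$.
\end{proof}

\begin{thm}\label{thm:neighbours}
Suppose that $\pi_0(M)\to\pi_0(L)$ is a bijection for every $L\in\mathcal L$ and every kernel $M$ in $L$. Then $\G(L_0)$ is connected.
\end{thm}

\begin{proof}
Write $[e]_L$ for the component of $\G(L)$ containing $e$. If $L$ and $L'$ are neighbours, the hypothesis gives a bijection
\[
 t_{L,L'}:\pi_0(L)\to\pi_0(L\cap L')\to\pi_0(L'),
\]
which sends $[e]_L$ to $[e]_{L'}$ for every unit vector $e\in L\cap L'$. Composing these maps along a geodesic from $L$ to $L_0$, we obtain a map $t_L:\pi_0(L)\to\pi_0(L_0)$.

We claim that $t_L$ does not depend on the geodesic. By induction on $d(L,L_0)$ it is enough to compare geodesics which begin $L,L_1,L_3$ and $L,L_2,L_3$, as in Lemma \ref{lemma:square}, and agree thereafter. Every component of $\G(L)$ is $[e]_L$ for some $e$ belonging to all four lattices, and both routes send it to $[e]_{L_3}$. This proves the claim.

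Now let $e$ be a unit vector of $\Lambda$ and put $L_e=L_0[\OO e]$. Suppose that $e\in L\in\mathcal L$. By \eqref{eq:gate}, a geodesic from $L$ to $L_e$ followed by a geodesic from $L_e$ to $L_0$ is a geodesic. By \eqref{eq:between}, every lattice in the first part contains $e$. Therefore
\[
 \kappa(e)=t_L([e]_L)=t_{L_e}([e]_{L_e})
\]
is an element of $\pi_0(L_0)$ which depends only on $e$. If $e\in L_0$, then $\kappa(e)=[e]_{L_0}$. If $e$ and $f$ are orthogonal unit vectors of $\Lambda$, they are adjacent in the graph of $L_0[\OO e+\OO f]$, and so $\kappa(e)=\kappa(f)$.

Finally, let $e,e'$ be distinct non-adjacent vertices of $\G(L_0)$. If $\Norm((e'\mid e))>1$, then by Lemma \ref{lemma:denominators} they are orthogonal to a unit vector $f\in\Lambda$, whence
\[
 [e]_{L_0}=\kappa(f)=[e']_{L_0}.
\]
If $\Norm((e'\mid e))=1$, we may suppose that $e'=e+\nu\rho$ for a primitive null vector $\rho\in L_0\cap e^\perp$. Extend $\rho$ to a hyperbolic pair in $L_0\cap e^\perp$ and apply Lemma \ref{lemma:parallel}.
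\end{proof}

\section{The groups $\Gamma_n$}
\begin{thm}\label{thm:connected}
Let $L$ be self-dual of signature $(n,1)$, where $n\ge3$. Then $\G(M)$ is connected for every kernel $M$ in $L$. In particular $\G(I_{n,1})$ is connected.
\end{thm}

\begin{proof}
We use induction on $n$. The hypothesis of Lemma \ref{lemma:compare} holds for every kernel $M$ in every self-dual lattice $L$ of signature $(n,1)$. For $n=3$ this is Theorem \ref{thm:base}. For $n>3$ it holds because $M\cap e^\perp$ is a kernel in the self-dual lattice $L\cap e^\perp$ of signature $(n-1,1)$.

Thus all the maps $\pi_0(M)\to\pi_0(L)$ are bijections. By Theorem \ref{thm:neighbours} the graphs $\G(L)$ are connected, and hence so are the graphs $\G(M)$.
\end{proof}

Regard $\Gamma_{n-1}$ as the subgroup of $\Gamma_n$ fixing $e_n$. For $2\le h\le n$, let $\tau_h=s_{e_{h-1}-e_h,-1}$ be the reflection which interchanges $e_{h-1}$ and $e_h$.

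\begin{thm}\label{thm:main}
For every $n\ge2$ the group $\Gamma_n$ is generated by $n+4$ reflections, namely $\tau_3,\dots,\tau_n$ and the six reflections of Theorem \ref{thm:two}. In particular, $X_n$ admits a discrete reflection group of finite covolume.
\end{thm}

\begin{proof}
By Theorem \ref{thm:two} and induction it suffices to show, for $n\ge3$, that $R=\langle\Gamma_{n-1},\tau_n\rangle$ is $\Gamma_n$. The group $R$ contains $s_{e_n,\xi}=\tau_ns_{e_{n-1},\xi}\tau_n$ for $1\ne\xi\in\mathcal D_3$. Hence it contains the stabiliser $\Gamma_{n-1}\times\mathcal D_3$ of the vertex $e_n$ of $\G(I_{n,1})$.

By Lemma \ref{lemma:unique}, $\Gamma_{n-1}$ is transitive on the unit vectors of $I_{n-1,1}$, and so on the vertices adjacent to $e_n$. Since $e_n\tau_n=e_{n-1}$, the $R$-orbit of $e_n$ contains all these vertices. By Theorem \ref{thm:connected} it contains every vertex, and therefore $R=\Gamma_n$.
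\end{proof}

\begin{cor}
For every $n\ge2$ the group $\Gamma_n$ is generated by seven elements, and the orbit space $X_n/\Gamma_n$ is simply connected.
\end{cor}

\begin{proof}
The group $\Gamma_2$ contains $\tau_2$. So the six generators of $\Gamma_2$ and the cyclic permutation of $e_1,\dots,e_n$ generate $\Gamma_n$. By Armstrong's theorem \cite{armstrong}, the fundamental group of $X_n/\Gamma_n$ is the quotient of $\Gamma_n$ by the subgroup generated by the elements with a fixed point in $X_n$. Every reflection has a fixed point.
\end{proof}

\begin{rems}\leavevmode
\begin{enumerate}[1)]
\item The stabiliser of the vector $e_0$ in $\Gamma_n$ is the finite imprimitive reflection group $\mathcal D_3\wr\Sym(n)$. For $n=2$ this is the group $G(\mathcal D_3,\mathcal D_3,\mathbf 1)$ of \cite{cohen,taylor}. By Theorem \ref{thm:main}, $\Gamma_n$ is generated by this finite group and $\Gamma_2$.
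\item The groups $\Gamma_n$ contain translations, so they are not cocompact. We do not decide whether there are cocompact quaternionic hyperbolic reflection groups in every dimension.
\item We make no claim for the Hurwitz integers. Their elements of norm 2 generate a proper ideal, so the proof of Lemma \ref{lemma:parallel} does not apply to them. This is the reason for choosing an order in which 2 is split.
\end{enumerate}
\end{rems}

\end{document}
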